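\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\g}{{\mathfrak{g}}}
\newcommand{\A}{{\mathcal{A}}}
\newcommand{\X}{{\mathcal{X}}}
\newcommand{\Sk}{{\mathrm{Sk}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Skein modules at first order and Reidemeister torsion.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove March\'e's conjecture that the square root of the Reidemeister
torsion solves the transport equations defined by the skein module of a
3-manifold with boundary, and extend it to all connected reductive groups.
For a knot we deduce that the peripheral ideal annihilates a WKB series
whose leading amplitude is the square root of the torsion.
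\end{abstract}

\section{Introduction}

In this paper we study the skein module of a compact connected oriented
3-manifold $M$ with non-empty boundary $\Sigma$, to first order in the
quantum parameter $\hbar$. A skein $p$ on $\Sigma$ has a symbol
$P + \hbar P'$, where $P$ and $P'$ are functions on the character variety of
$\Sigma$. If $p$ becomes zero in $M$ then $P$ vanishes on the characters of
$M$, and one would like to know what happens to $P'$. The regular characters
of $M$ form an immersed Lagrangian submanifold, on which the adjoint
Reidemeister torsion is a volume form $\tau$. March\'e \cite{Ma} conjectured
that, for the Kauffman bracket, the answer is given by $\tau$ and the
Hamiltonian vector field $X_P$. With our normalization of $\hbar$ and of the
Poisson bracket, the conjectured relation reads
\begin{equation}
\label{conj}
P' + \frac{1}{2} \dv_\tau X_P = 0.
\end{equation}
In other words, the half-density $\sqrt{\tau}$ should solve the transport
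equation of $p$.

Equations of this type were found by Charles and March\'e for the figure
eight knot and for torus knots. They are a main step in the proof of Witten's
asymptotic conjecture for surgeries on the figure eight knot, cf. \cite{CM}.
The general conjecture is proved in \cite{Ma} in particular cases. A closely
related prediction of Chern--Simons theory says that the torsion is the
one-loop term of the wave function of the quantum $A$-polynomial, cf.
\cite{GM}, \cite{DGLZ} and \cite{GS}.

We prove \eqref{conj} for every $M$, cf. Theorem \ref{main} of Section 3.3.
The same proof works for the skein module of any connected reductive group
and allows reducible representations. It also covers skeins $p$ which vanish
in $M$ only modulo $\hbar$. We derive it from an identity valid at
\textit{all} representations, regular or not, cf. Theorem \ref{general} of
Section 3.2.

The computation is done on a Heegaard surface. Each attaching curve imposes
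a coisotropic constraint, and we show that the first order term of a handle
slide is, up to sign, one half of the trace with which its Hamiltonian field
acts on the constraint equations. The description of a first order module on
a coisotropic subvariety by an operator on its conormal bundle, subject to
a Leibniz rule with coefficient $\frac{1}{2}$, appears in \cite{BGP}; we use
a form of this rule in Lemma \ref{local}. Skein modules are studied through
deformation quantization modules in \cite{GJS} and \cite{SP}, but we will not
need the main results of these papers.

When $\Sigma$ is a torus, the Kauffman bracket skeins which vanish in $M$
form the peripheral ideal of \cite{FGL}. For a knot exterior its elements are
recurrences of the colored Jones function. We show that all of them
annihilate, to all orders in $\hbar$, a common WKB series with leading
amplitude $\sqrt{\tau}$. This applies to the geometric component of every
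hyperbolic knot and is explained in Section 4, cf. Theorem \ref{wkb} and
Corollary \ref{knots}.

\section{Generalities}

Let $G$ be a connected complex reductive group, $\langle\ ,\ \rangle$ a
non-degenerate invariant symmetric form on its Lie algebra $\g$, and
$\{e_r\}$ an orthonormal basis. We write $R(Y)$ for the scheme of
representations of $\pi_1(Y)$ in $G$ (the product over the components, if $Y$
is disconnected). When a representation $\rho$ is given, $H^i(Y)$ stands for
cohomology with coefficients in its adjoint local system.

\subsection{Diagrams and vector fields.}

A \textit{diagram} $D$ on an oriented surface is a generic projection of a
ribbon graph in the thickened surface, with blackboard framing. Its edges are
oriented and labelled by finite dimensional representations of $G$, and its
vertices by intertwiners. Parallel transport along the edges and contraction
at the vertices give an invariant function $f_D$ on representations of the
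surface.

If $y$ is a point of an edge and $x$ belongs to the adjoint fiber at $y$, we
denote by $f_D(x_y)$ the result of inserting $x$ at $y$. We use similar
notation for several insertions, and for insertions of group elements. The
formula $\langle \nabla_y f_D, x \rangle = f_D(x_y)$ defines a flat section
$\nabla f_D$ along each edge. For a transverse intersection point $y$ of two
oriented curves, $\varepsilon_y(\gamma, \gamma') = \pm 1$ is the sign of the
frame formed by their tangent vectors.

Let $s$ be a flat adjoint section over a subsurface $W$ whose boundary is
transverse to $D$. Since transports and intertwiners commute with $s$, for an
insertion $v$ at a point $o$ we have
\begin{equation}
\label{stokes}
\sum_{y \in D \cap \partial W} \varepsilon_y(D, \partial W) f_D(s_y, v_o) =
\begin{cases}
f_D([s, v]_o) = \langle [\nabla_o f_D, s], v \rangle, & o \in W,\\
0, & o \notin W.
\end{cases}
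\end{equation}
Here the sign is $+1$ where $D$ leaves $W$. Without the insertion $v$ the sum
is zero. Taking $W$ to be a disc around a vertex we see that the edges of $D$,
with coefficients $\nabla f_D$, form a twisted 1-cycle $z_D$.

Any twisted 1-cycle $z$ deforms the local system over $\C[\delta]/\delta^2$:
in the transport along a path $\gamma$ one inserts
$1 + \delta\, \varepsilon_y(z, \gamma) z_y$ at each intersection point $y$.
Denote by $X_D$ the deformation defined by $z_D$. On a closed surface
$\Sigma$ this is a class in $H^1(\Sigma)$ dual to $df_D$, so it depends only
on $f_D$. It is the Hamiltonian field of $f_D$ for the Goldman bracket
\cite{Go}
$$
\{f_D, f_{D'}\} = X_D f_{D'} = \sum_{y \in D \cap D'} \varepsilon_y(D, D')
\langle \nabla_y f_D, \nabla_y f_{D'} \rangle.
$$
If $F$ is a connected surface with a base point $*$ on its boundary, and $D$
lies in the interior of $F$, then $X_D$ is a $G$-invariant vector field on
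$R(F) = G^N$. The formula in the next proof is essentially that of Fock and
Rosly \cite{FR}.

\begin{lemma}
\label{haar}
The vector field $X_D$ on $R(F)$ is a linear function of $df_D$, and it
preserves the Haar volume form.
\end{lemma}
\textit{Proof.} Present $F$ as a disc $\Delta$ with $N$ bands, so that
$* \in \partial \Delta$ and $D$ meets the bands in parallel strands. Number
the $2N$ feet of the bands counterclockwise starting from $*$, and trivialize
the local system over $\Delta$. Let $e_{r,i}$ be the vector field on $G^N$
which inserts $e_r$ when a path leaves $\Delta$ through the $i$-th foot, and
$-e_r$ when it enters. This is a left or right invariant field on one factor.

Represent the generator corresponding to a band by a loop which goes
counterclockwise along $\partial \Delta$, follows one side of the band, and
returns clockwise along $\partial \Delta$. This loop meets $D$ only in the
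feet. As $F$ is oriented, a side of a band joins the first corner of one foot
to the last corner of the other. Hence for $f = f_D$ we get
\begin{equation}
\label{fr}
X_D = \sum_{i,j,r} m_{ij}\, (e_{r,j} f)\, e_{r,i},
\end{equation}
where $m_{ij} = 1$ for $j < i$, $m_{ij} = 0$ for $j > i$, and $m_{ii}$ equals
$1$ for one foot of each band and $0$ for the other. This proves the first
assertion.

The divergence of \eqref{fr} is $\sum m_{ij} C_{ij} f$ with
$C_{ij} = \sum_r e_{r,i} e_{r,j}$. We have $C_{ij} = C_{ji}$, and the Casimir
operators $C_{ii}$ for the two feet of a band coincide. Thus the divergence
is $\frac{1}{2} \sum_r (\sum_i e_{r,i})^2 f$, which vanishes because $f$ is
invariant under conjugation. $\square$

\bigskip
\noindent
We define $X_f$ by \eqref{fr} for any invariant rational function $f$ on
$R(F)$. By the same argument it has zero divergence.

\subsection{Two skein theories.}

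Below $\Sk$ denotes either of the following skein modules over
$\C[\hbar]/\hbar^2$. For a surface we mean the skein algebra of its product
with $[0,1]$, in which the left factor is placed on top. The \textit{symbol}
of a diagram is
\begin{equation}
\label{symbol}
\sigma(D) = f_D + \frac{\hbar}{2} \sum_{y} \varepsilon_y
\sum_r f_D\big((e_r)_{y^+}, (e_r)_{y^-}\big),
\end{equation}
cf. \cite{AMR}. Here $y$ runs over the crossings, $y^+$ and $y^-$ are the
points on the upper and the lower strand, and $\varepsilon_y$ is the
intersection sign of these two strands, in this order.

\bigskip
\noindent
\textbf{Example 1.} Modulo $\hbar^2$ the Drinfeld category \cite{Dr} is the
usual tensor category of representations of $G$, with the flip composed with
$1 + \frac{\hbar}{2} \sum e_r \otimes e_r$ as braiding and
$1 + \frac{\hbar}{2} \sum e_r^2$ as twist. It is the first order form of the
category of representations of the quantum group. Its skein module is spanned
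by labelled ribbon graphs, modulo isotopy and the relations given in a ball
by the functor of \cite{RT}. Over a disc, with the local system trivialized,
formula \eqref{symbol} is exactly this functor. Hence $\sigma$ is well
defined on the skein algebra.

\bigskip
\noindent
\textbf{Example 2.} Consider the Kauffman bracket skein module with
$A = -e^{\hbar/4}$. Take $G = SL_2$ and $\langle x, x' \rangle = \tr(xx')$.
For a link diagram, oriented arbitrarily, let $f_D$ be the product of the
functions $-\tr \rho(\gamma)$ over its components $\gamma$. If $D_0$ and
$D_\infty$ are the oriented and the non-oriented smoothings at $y$, then
$f_D = - f_{D_0} - f_{D_\infty}$. On $\C^2 \otimes \C^2$ the tensor
$\sum e_r \otimes e_r$ acts as the flip minus $\frac{1}{2}$. So the term of
$y$ in \eqref{symbol} is
$$
\frac{\hbar}{2} \varepsilon_y \Big(- f_{D_0} - \frac{1}{2} f_D\Big) =
- \frac{\hbar}{4} \varepsilon_y (f_{D_0} - f_{D_\infty}),
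$$
which is the first order term of the Kauffman relation. Also
$-A^2 - A^{-2} = -2$ modulo $\hbar^2$. Thus $\sigma$ is obtained by expanding
a skein in the basis of multicurves and replacing each multicurve $D$ by
$f_D$. This is the skein theory considered in \cite{Ma}. By \cite{PS} the
Kauffman module modulo $\hbar$ is the ring of functions on the character
scheme, so in this example $\sigma$ is an isomorphism onto the invariant
functions with coefficients in $\C[\hbar]/\hbar^2$.

\bigskip
\noindent
In both examples \eqref{symbol} shows that $\sigma$ takes the product of
skeins to the product $f * f' = ff' + \frac{\hbar}{2} \{f, f'\}$, cf.
\cite{BFK}.

Let $c \subset F$ be a simple closed curve and $D$ a diagram transverse to
it. Let $D'$ be the sum of $D$ with a parallel copy $c'$ of $c$, taken along a
short band which meets neither $c$ nor the rest of $D$. We call $D' - D$ a
\textit{lower slide} over $c$ if $c'$ passes under $D$ at all crossings, and
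an \textit{upper slide} if it passes over $D$.

Attaching a 2-handle to $F \times [0,1]$ along $c \times \{0\}$, resp.
$c \times \{1\}$, replaces the skein module by its quotient by the span of
the lower, resp. upper, slides, cf. \cite{Pr}. The same holds for several
handles. Indeed, graphs and the balls of skein relations can be moved off the
cocores, and a generic isotopy crosses a cocore finitely many times, at
interior points of edges. Each crossing is a band sum, and a long or twisted
band can be absorbed into $D$ by an isotopy.

\subsection{The torsion volume form.}

The adjoint Reidemeister torsion of $M$ is an element of
$\det H^0(M) \otimes \det H^1(M)^* \otimes \det H^2(M)$, defined up to sign.
We call $\rho \in R(M)$ \textit{regular} if
\begin{itemize}
\item $R(M)$ is smooth at $\rho$, and the dimensions of $H^0(M)$ and
$H^0(\Sigma)$ are constant near $\rho$;
\item the form $\langle\ ,\ \rangle$ is non-degenerate on $H^0(M)$ and on
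$H^0(\Sigma)$;
\item the map $H^1(M) \to H^1(\Sigma)$ is injective.
\end{itemize}
By Poincar\'e duality the last condition gives an exact sequence
\begin{equation}
\label{seq}
0 \to H^0(M) \to H^0(\Sigma) \to H^2(M)^* \to 0.
\end{equation}
Orthonormal bases of the first two terms give volume elements on $H^0(M)$ and
$H^2(M)$. The torsion then becomes a volume element $\tau$ on $H^1(M)$. For
irreducible $SL_2$-representations and torus boundary this is the usual
normalization, cf. \cite{Po} and \cite{Du}.

Near a regular point the $G$-orbits have constant dimension, and their local
space is a manifold $\X(M)$ with tangent spaces $H^1(M)$. For an irreducible
$SL_2$-representation it is a germ of the character variety. Thus $\tau$ is a
volume form on $\X(M)$, and we define the divergence by
$L_X \tau = (\dv_\tau X) \tau$.

Let $M^\circ$ be $M$ with an open ball removed. This adds a copy of $\g$ to
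the last two terms of \eqref{seq}, and changes neither regularity nor $\tau$.

\section{The transport equation}

From now on we present $M$ as a handlebody $H$ of genus $g \geq 2$ with
2-handles attached along curves $\beta_1, \ldots, \beta_k$ in $S = \partial H$.
Let $\alpha_1, \ldots, \alpha_g$ be a complete system of meridians of $H$, and
$F \subset S$ the complement of an open disc disjoint from all these curves.
Then $M$ is $F \times [0,1]$ with 2-handles attached along
$\alpha_i \times \{0\}$ and $\beta_j \times \{1\}$. Therefore $\Sk(M)$ is the
quotient of $\Sk(F)$ by the lower slides over the $\alpha_i$ and the upper
slides over the $\beta_j$. We orient $S$ and $\Sigma$ as the boundaries of $H$
and $M$.

\subsection{Handle slides.}

Let $c_1, \ldots, c_n$ be disjoint oriented simple closed curves in the
interior of $F$, and set $c_0 = \partial F$. Connect a marked point of each
$c_i$ to $*$ by a path (the constant path for $c_0$). Let $Z \subset R(F)$ be
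the set where all $c_i$ have trivial holonomy. Near $Z$ the logarithms of
these holonomies give a holomorphic map $\mu = (\mu_0, \ldots, \mu_n)$ to
$\g^{n+1}$. At a point of $Z$ we view the $i$-th copy of $\g$ as the space of
flat sections near $c_i$.

Let $W$ be a component of the surface obtained by cutting $F$ along the
curves. For $\rho \in Z$ and $s \in H^0(W)$ define a linear form on
$\g^{n+1}$ by
$$
\ell_s(v) = \sum \pm \langle s, v_i \rangle.
$$
The sum is over the boundary circles of $W$, and the sign compares the
orientation of $\partial W$ with that of $c_i$. If we attach a disc to each
$c_i$, then $v$ is a 2-cochain supported on the discs, $d\mu$ is the
coboundary, and $\ell_s$ is the evaluation on the closed surface containing
$W$ with coefficient $s$. In particular $\ell_s \circ d\mu = 0$.

We say that a vector field $X$ and a holomorphic function $\Lambda$ with
values in $End(\g^{n+1})$, both defined near $Z$, form an \textit{adapted
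pair} if
\begin{itemize}
\item $X \mu = \Lambda \mu$, and the row and the column of $\Lambda$
corresponding to $c_0$ are zero;
\item for all $\rho \in Z$ and all $W$, the sections $s \in H^0(W)$ extend,
linearly in $s$, to flat sections $s_\delta$ for the deformation
$\rho + \delta X$, in such a way that
\begin{equation}
\label{adapted}
\langle s_\delta, s'_\delta \rangle = \langle s, s' \rangle, \qquad
\ell_{s_\delta} \circ (1 + \delta \Lambda) = \ell_s.
\end{equation}
\end{itemize}
These conditions are linear in $X$, $\Lambda$ and the $\delta$-term of
$s_\delta$, so adapted pairs form a vector space.

\begin{prop}
\label{slide}
\begin{enumerate}
\item If $D$ is disjoint from the curves $c_i$, there is an adapted pair
$(X_D, \Lambda)$ with $\tr \Lambda = 0$.
\item Let $b$ be a slide over $c_j$, $j \geq 1$, and
$\sigma(b) = b_0 + \hbar b_1$. Then $b_0$ vanishes on $Z$, and there is an
adapted pair $(X_{b_0}, \Lambda)$ such that on $Z$
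$$
\tr \Lambda = 2 b_1 \textrm{ for a lower slide}, \qquad
\tr \Lambda = - 2 b_1 \textrm{ for an upper slide}.
$$
At the points of $Z$ the image of $X_{b_0}$ in each $H^1(W)$ is zero.
\end{enumerate}
\end{prop}
\textit{Proof.} Consider the deformation given by a twisted cycle $z$ in
general position. The variation of $\mu_i$ has two parts. One comes from
$z \cap c_i$. The other comes from the intersections of $z$ with the
connecting path, and has the form $[x_i, \mu_i]$. It contributes the
traceless diagonal block $\mathrm{ad}\, x_i$ to $\Lambda$. The same change of
transport along the path acts on $s$, so by invariance of the form this block
cancels in \eqref{adapted}. We may therefore ignore it and compute in the
fibers at the marked points. Note that $z$ does not meet $c_0$.

In the first case nothing else contributes to $\Lambda$. The left hand side
of \eqref{stokes} is empty, so $s$ commutes with $\nabla f_D$ along
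$D \cap W$. Hence $s$ stays flat and we can take $s_\delta = s$.

In the second case let $b = D' - D$, with the band attached at a point $o$ of
$D$. We may reverse $c_j$, and we may reverse an edge while dualizing its
label. So assume that $o$ and $c'$ lie to the left of $c_j$ and that $D'$
runs along $c'$ in the direction of $c_j$. Set $w = \nabla_o f_D$. Then
$f_{D'}$ is $f_D$ with $\exp \mu_j$ inserted at $o$, and so
\begin{equation}
\label{bzero}
b_0 = \langle w, \mu_j \rangle + O(\mu_j^2).
\end{equation}
The diagrams $D$ and $D'$ meet each $c_i$ in the same points $y$, and at such
a point
$$
\nabla_y f_{D'} - \nabla_y f_D =
\sum_r f_D\big((e_r)_y, (\mu_j)_o\big) e_r + O(\mu_j^2).
$$
It follows that $X_{b_0} \mu = \Lambda \mu$ for a holomorphic $\Lambda$ which
is given on $Z$ by
\begin{equation}
\label{lambda}
(\Lambda v)_i = \sum_{y \in D \cap c_i} \varepsilon_y(D, c_i)
\sum_r f_D\big((e_r)_y, (v_j)_o\big) e_r.
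\end{equation}
Only the block with $i = j$ is diagonal, so
\begin{equation}
\label{trace}
\tr \Lambda = \sum_{y \in D \cap c_j} \varepsilon_y(D, c_j)
\sum_r f_D\big((e_r)_y, (e_r)_o\big).
\end{equation}

Now compute $b_1$ on $Z$ from \eqref{symbol}. The crossings of $D$ give equal
terms for $D$ and $D'$. The other crossings of $D'$ correspond to the points
$y \in D \cap c_j$. Their sign is $\varepsilon_y(D, c_j)$ for a lower slide
and the opposite one for an upper slide. Since the holonomy of $c'$ is
trivial, the insertion on $c'$ can be moved to $o$. Thus $\pm 2 b_1$ is equal
to \eqref{trace}.

At a point of $Z$ the cycle $z_{D'} - z_D$ is the curve $c'$ with coefficient
$w$. Loops in $W$ can be pushed off $c'$, which proves the assertion about
$H^1(W)$.

It remains to check \eqref{adapted}. If $o \notin W$ then
$c' \cap W = \emptyset$. We take $s_\delta = s$, and
$\ell_s \circ \Lambda = 0$ by \eqref{stokes} and \eqref{lambda}. If $o \in W$
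the same formulas give
$$
\ell_s(\Lambda v) = \langle [w, s], v_j \rangle.
$$
A path $\gamma$ which crosses $c'$ towards $c_j$ has
$\varepsilon(c', \gamma) = -1$. Hence $s$ extends to the flat section
$s_\delta$ equal to $s - \delta [w, s]$ between $c'$ and $c_j$, and to $s$
elsewhere. This extension preserves scalar products and satisfies
$\ell_{s_\delta}(v) = \ell_s(v) - \delta \langle [w, s], v_j \rangle$, as
required. $\square$

\subsection{Arbitrary representations.}

Now let $\mu$, with values in $\g^m$ for $m = 1 + g + k$, consist of the
logarithms of the holonomies of $\partial F$, all $\alpha_i$ and all
$\beta_j$. Its zero scheme is $R(M)$. The union of $F$ with discs attached
along these curves is a spine of $M^\circ$. After collapsing $F$ to a bouquet
of circles, its twisted cochain complex becomes
$$
\g \to T_\rho R(F) \stackrel{d\mu}{\longrightarrow} \g^m.
$$
On the smooth locus of $R(M)$ we get an exact sequence of vector bundles
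\begin{equation}
\label{four}
0 \to T R(M) \to T R(F) \to \g^m \to H^2(M^\circ) \to 0.
\end{equation}
The Haar form and the basis $\{e_r\}$ thus define a section $\mathbf{t}$ of
$\det T^* R(M) \otimes \det H^2(M^\circ)$. By the definition of Reidemeister
torsion, $\mathbf{t}$ corresponds to the torsion of $M^\circ$ under the
isomorphism of determinants given by
\begin{equation}
\label{orbit}
0 \to H^0(M) \to \g \to T_\rho R(M) \to H^1(M) \to 0.
\end{equation}
For this interpretation of torsion through Haar forms cf. \cite{Du}.

\begin{theorem}
\label{general}
Let $p \in \Sk(\Sigma)$ have symbol $P + \hbar P'$. Suppose that its image in
$\Sk(M)$ is $\hbar q$, and let $Q$ be the function on $R(M)$ defined by $q$
modulo $\hbar$. Then $P$ vanishes on $R(M)$. There exist a $G$-invariant
divergence free vector field $\xi$ on $R(F)$ and a holomorphic matrix function
$\Lambda$ near $R(M)$ such that $\xi \mu = \Lambda \mu$ and, at every point of
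$R(M)$,
$$
\xi|_\Sigma = X_P \textrm{ in } H^1(\Sigma), \qquad \tr \Lambda = 2(P' - Q).
$$
On the smooth locus of $R(M)$ the operator $v \mapsto \xi v - \Lambda v$
descends to $H^2(M^\circ)$, and for the resulting Lie derivative
\begin{equation}
\label{lie}
L_\xi \mathbf{t} = 2 (Q - P')\, \mathbf{t}.
\end{equation}
\end{theorem}
\textit{Proof.} The surface $\Sigma$ is obtained from $F$ by cutting along
the $\beta_j$ and capping off all boundary circles. Moving diagrams off the
caps we represent $p$ by a combination $\widetilde{p}$ of diagrams on $F$
disjoint from the $\beta_j$. Its symbol
$\widetilde{P} + \hbar \widetilde{P}'$ agrees with $P + \hbar P'$ on $R(M)$.
Lift $q$ to $\widetilde{q} \in \Sk(F)$. Then
$$
\widetilde{p} = a + b + \hbar \widetilde{q},
$$
where $a$ is a combination of lower slides over the $\alpha_i$ and $b$ is a
combination of upper slides over the $\beta_j$. Taking symbols we get
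$\widetilde{P} = a_0 + b_0$ on $R(F)$. On $R(M)$ we get $P = 0$ and
$P' - Q = a_1 + b_1$. By Lemma \ref{haar} the field
$$
\xi = X_{a_0} = X_{\widetilde{P}} - X_{b_0}
$$
has zero divergence.

Apply Proposition \ref{slide} to the curves $\alpha_i$ and the first
expression for $\xi$. This gives an adapted pair $(\xi, \Lambda_\alpha)$ with
$\tr \Lambda_\alpha = 2 a_1$ on $R(M)$. The coefficients of $a$ may involve
$\hbar$, but $\hbar$ times a slide has zero symbol on $R(M)$. Next apply the
proposition to the curves $\beta_j$ and the second expression. This gives an
adapted pair $(\xi, \Lambda_\beta)$ with $\tr \Lambda_\beta = 2 b_1$.

Both matrices have zero row and column for $\partial F$, so together they
form a block diagonal matrix $\Lambda$ with $\xi \mu = \Lambda \mu$ and trace
$2(a_1 + b_1)$. The space $H^1(\Sigma)$ embeds into the sum of the $H^1(W)$
for the curves $\beta_j$, where the image of $X_{b_0}$ is zero. Hence
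$\xi|_\Sigma = X_P$.

For any vector field $\eta$ on $R(F)$ we have, along $R(M)$,
$$
d\mu([\xi, \eta]) = \xi(\eta \mu) - \eta(\Lambda \mu) =
(\xi - \Lambda)\, d\mu(\eta).
$$
So the Lie derivative on the first two terms of \eqref{four}, and
$\xi - \Lambda$ on the last two, commute with the maps. Passing to
determinants we obtain
$L_\xi \mathbf{t} = (\dv \xi - \tr \Lambda) \mathbf{t}$, which is
\eqref{lie}. $\square$

\subsection{Regular representations.}

\begin{theorem}
\label{main}
Let $p$, $P$, $P'$ and $Q$ be as in Theorem \ref{general}. Near any regular
representation $X_P$ is tangent to $\X(M)$, and
$$
P' + \frac{1}{2} \dv_\tau X_P = Q.
$$
In particular, \eqref{conj} holds for every $p$ in the kernel of
$\Sk(\Sigma) \to \Sk(M)$.
\end{theorem}
\textit{Proof.} The invariant field $\xi$ descends to $\X(M)$. Its image
under the injection $H^1(M) \to H^1(\Sigma)$ is $X_P$, which proves the first
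assertion.

We claim that $\xi - \Lambda$ preserves the volume element of
$H^2(M^\circ)$. The components of $\partial M^\circ$ are obtained by capping
off the surfaces $W$. Those for the curves $\beta_j$ give $\Sigma$, and the
single one for the curves $\alpha_i$ gives the additional sphere. Up to a
sign on the sphere, the surjection
$H^0(\partial M^\circ) \to H^2(M^\circ)^*$ of \eqref{seq} is
$s \mapsto \ell_s$.

By regularity \eqref{seq} is a sequence of vector bundles near $\rho$. Since
both $(\xi, \Lambda_\alpha)$ and $(\xi, \Lambda_\beta)$ are adapted,
$s \mapsto s_\delta$ defines an infinitesimal transport along $\xi$ in its
middle term. By the second equation of \eqref{adapted} this transport
preserves the kernel $H^0(M)$, and induces on the quotient the transport dual
to $1 + \delta \Lambda$. By the first equation it is orthogonal on the middle
term, hence also on the kernel. So it preserves all three volume elements, and
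the claim follows.

We can now regard $\mathbf{t}$ as a volume form on $R(M)$, and \eqref{lie}
says that the divergence of $\xi$ with respect to it is $2(Q - P')$. By
\eqref{orbit} this form is the product of $\tau$ and the volume form along the
orbits coming from $\g/H^0(M)$. The flow of $\xi$ commutes with $G$, so it
preserves the stabilizers and the volume along the orbits. Hence
$\dv_\tau X_P = 2(Q - P')$. $\square$

\bigskip
\noindent
In the next section we will need to allow denominators.

\begin{lemma}
\label{local}
Let $\rho$ be regular, $h$ a linear combination of functions $f_D$ on $R(F)$
with $h(\rho) \neq 0$, and $\phi = 1/h$. Let $p \in \Sk(\Sigma)$, and let
$\widetilde{p}$ be its representative on $F$ as above. Suppose that
\begin{equation}
\label{denom}
\sigma(\widetilde{p}) = \phi * \sigma(a) + \sigma(b) * \phi + \hbar Q,
\end{equation}
where $a$ and $b$ are combinations of lower slides over the $\alpha_i$ and
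upper slides over the $\beta_j$, respectively. Then
$P' + \frac{1}{2} \dv_\tau X_P = Q$ near $\rho$.
\end{lemma}
\textit{Proof.} Consider one slide with symbol $b_0 + \hbar b_1$ and adapted
pair $(X_{b_0}, \Lambda)$. We have
$X_{\phi b_0} = \phi X_{b_0} + b_0 X_\phi$. By \eqref{bzero} this field acts
on $\mu$ by a matrix $\Lambda'$ which is given on $Z$ by
$$
\Lambda' v = \phi \Lambda v + \langle w, v_j \rangle\, d\mu(X_\phi).
$$
On $Z$ the field equals $\phi X_{b_0}$. Since $\ell_s \circ d\mu = 0$ and
$X_\phi \mu_0 = 0$, the pair $(X_{\phi b_0}, \Lambda')$ is adapted near
$\rho$. Its trace is
$$
\phi \tr \Lambda + \{\phi, b_0\} =
\pm 2 \Big(\phi b_1 \pm \frac{1}{2} \{\phi, b_0\}\Big).
$$
For a lower slide this is twice the $\hbar$-term of
$\phi * (b_0 + \hbar b_1)$, and for an upper slide it is minus twice the
$\hbar$-term of $(b_0 + \hbar b_1) * \phi$. Thus Proposition \ref{slide} holds
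for these products, and the proofs of Theorems \ref{general} and \ref{main}
apply with $\xi = X_{\phi a_0}$. $\square$

\section{The case of a torus boundary.}

In this section $\Sigma$ is a torus and $G = SL_2$. We write $K$ for the
Kauffman bracket skein module over $\C[[\hbar]]$ with $A = -e^{\hbar/4}$, and
$\X$ for character schemes. The \textit{peripheral ideal} is the kernel of
$K(\Sigma) \to K(M)$.

\subsection{Difference operators.}

Choose a basis $\mathfrak{m}, \mathfrak{l}$ of $H_1(\Sigma, \mathbb{Z})$ with
$\mathfrak{l} \cdot \mathfrak{m} = 1$, and let $e^u$, $e^v$ be their
eigenvalues on a common eigenvector. Then $\{v, u\} = \frac{1}{2}$. Set
$\widehat{v} = \frac{\hbar}{2} \partial_u$. By the theorem of Frohman and
Gelca \cite{FG}, sending the simple closed curve of class
$i\mathfrak{m} + j\mathfrak{l}$ to
$- e^{iu + j\widehat{v}} - e^{-iu - j\widehat{v}}$, for coprime integers $i$
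and $j$, defines an isomorphism $p \mapsto \widehat{p}$. Its target is the
algebra of those finite sums $\sum c_{ij}(\hbar) e^{iu + j\widehat{v}}$ which
are invariant under $(u, \widehat{v}) \mapsto (-u, -\widehat{v})$. The symbol
of $p$ is $\sum c_{ij} e^{iu + jv}$ modulo $\hbar^2$.

Suppose that $P$ vanishes on a curve $v = v(u)$, so that
$X_P = \frac{1}{2} (\partial_v P) \partial_u$ on this curve, and let
$\Phi(u)$ be a primitive of $2v(u)$. Expanding
$e^{iu + j\widehat{v}} \psi(u) = e^{\hbar ij/4} e^{iu} \psi(u + j\hbar/2)$
we find, for $\psi = e^{\Phi/\hbar} (\psi_0 + \hbar \psi_1 + \ldots)$ with
$\psi_0$ invertible,
\begin{equation}
\label{expand}
\widehat{p}\, \psi = \Big( \hbar \big(P' + \tfrac{1}{2}
\dv_{\psi_0^2 du} X_P\big) + O(\hbar^2) \Big) \psi.
\end{equation}

\bigskip
\noindent
\textbf{Remark.} The signs can be checked on the solid torus in which
$\mathfrak{l}$ bounds a disc. Here $v = 0$ and $\tau$ is a constant multiple
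of $\sinh^2 u\, du$. The framing relation gives the peripheral element
$\widehat{p} = - 2\cosh(u + \widehat{v}) + 2 e^{3\hbar/4} \cosh u$. It has
$P' = \frac{3}{2} \cosh u$ and $X_P = - \sinh u\, \partial_u$, and indeed
$\dv_\tau X_P = -3 \cosh u$.

\subsection{A solution to all orders.}

\begin{theorem}
\label{wkb}
Let $\rho$ be an irreducible representation with $\dim H^1(M) = 1$, whose
restriction to $\Sigma$ is diagonalizable and not central. Then $\rho$ is
regular. Suppose that $u - u_0$ is a local coordinate on $\X(M)$ at $\rho$,
and write $\tau = T(u) du$. Then there is a formal series
$$
\psi = \exp\Big(\frac{2}{\hbar} \int v\, du\Big) \sqrt{T(u)}\,
\big(1 + \hbar \chi_1 + \hbar^2 \chi_2 + \ldots\big), \qquad
\chi_i \in \C[[u - u_0]],
$$
such that $\widehat{p}\, \psi = 0$ for all $p$ in the peripheral ideal.
\end{theorem}

Write $M = H \cup_S C$, where $C$ is a compression body. The group $\pi_1(C)$
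is the free product of $\mathbb{Z}^2$ and a free group of rank $g - 1$, and
the scheme of commuting pairs in $SL_2$ is smooth of dimension $4$ at
$\rho|_\Sigma$. Hence $\X(S)$, $\X(H)$ and $\X(C)$ are smooth at $\rho$, of
dimensions $6g - 6$, $3g - 3$ and $3g - 2$. The tangent spaces of the last two
intersect in the line $H^1(M)$. So they are transverse, and their
intersection $\X(M)$ is a smooth curve at $\rho$. The image of $H^1(M)$ in the
plane $H^1(\Sigma)$ is Lagrangian by duality. It follows that $\rho$ is
regular.

Skein algebras of surfaces and skein modules of handlebodies are free, cf.
\cite{Pr}. In particular $\A = K(S)$ is a quantization of $\X(S)$. Let
$\widehat{\A}$ be its completion at the smooth point $\rho$. This algebra is
complete, has no $\hbar$-torsion, and reduces modulo $\hbar$ to the completed
local ring, cf. \cite{BK}. Let $J$ be the kernel of $\A \to K(H)$, and $J'$
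the set of elements whose image in $K(C)$ is killed by a power of $\hbar$.
Then $J$ is a left ideal, $J'$ is a right ideal, and
\begin{equation}
\label{sat}
J \cap \hbar \A = \hbar J, \qquad J' \cap \hbar \A = \hbar J'.
\end{equation}
We begin with the following lemma.

\begin{lemma}
\label{flat}
The module $N = \widehat{\A}/(\widehat{\A} J + J' \widehat{\A})$ is complete
and has no $\hbar$-torsion. The quotient $N/\hbar N$ is the completed local
ring of $\X(M)$ at $\rho$.
\end{lemma}
\textit{Proof.} The reduction of $J$ modulo $\hbar$ is the ideal of $\X(H)$,
and the reduction of $J'$ contains the ideal of $\X(C)$. Gluing a solid torus
to $C$ along $\Sigma$ gives a handlebody, and $J'$ maps to zero in its skein
module because that module is free. So the reduction of $J'$ vanishes on all
representations of $\pi_1(C)$ which kill some slope of $\Sigma$. The subtori
of $(\C^*)^2$ defined by the slopes have Zariski dense union. Hence the
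reduction of $J'$ vanishes on $\X(C)$ near $\rho$, and by smoothness it is the
ideal of $\X(C)$ there.

Choose $x_1, \ldots, x_{3g-3} \in J$ and $y_1, \ldots, y_{3g-4} \in J'$ which
reduce to local equations of $\X(H)$ and $\X(C)$. By transversality all these
reductions together form a regular sequence. If $x \in J$, then by \eqref{sat}
there is $h \in \A$, invertible in $\widehat{\A}$, with
$hx \in \sum \A x_i + \hbar J$. Iterating, we obtain
$\widehat{\A} J = \sum \widehat{\A} x_i$, and similarly
$J' \widehat{\A} = \sum y_j \widehat{\A}$. This gives the description of
$N/\hbar N$. It also shows that $N$ is the cokernel of a continuous map of
linearly compact spaces, hence complete.

Suppose that $\hbar n = \sum a_i x_i + \sum y_j b_j$ in $\widehat{\A}$. Modulo
$\hbar$ this is a relation between the terms of a regular sequence, so it is a
sum of multiples of Koszul relations. Each such multiple lifts to an exact
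relation of the same shape. For a pair $x_i, x_j$ this follows from
$[x_i, x_j] \in \hbar J$, for a pair $y_i, y_j$ from
$[y_i, y_j] \in \hbar J'$, and for a mixed pair from
$(y_j c) x_i - y_j (c x_i) = 0$. After subtracting the lifts, all $a_i$ and
$b_j$ are divisible by $\hbar$. Thus $n$ is zero in $N$. $\square$

\bigskip
\noindent
\textit{Proof of the theorem.} The quotient $\A/J'$ is $K(C)$ modulo
torsion. It carries a left action of $K(\Sigma)$, in which $p$ acts as left
multiplication by a representative $\widetilde{p} \in \A$ disjoint from the
$\beta_j$. The same formula makes $N$ a left $K(\Sigma)$-module. Let
$1_N \in N$ be the class of $1$. If $p$ is peripheral, then $\widetilde{p}$
is a combination of slides, each of which lies in $J$ or in $J'$. So
$p \cdot 1_N = 0$.

If the reduction of $p$ vanishes at $\rho|_\Sigma$, then $\widetilde{p}$ lies
in the maximal ideal of $\widehat{\A}$. Hence the action on $N$ extends to the
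completion of $K(\Sigma)$ at $\rho|_\Sigma$. This representation is not
central, so the map $(\C^*)^2 \to \X(\Sigma)$ is \'etale over it. The
completion is therefore the Weyl algebra of formal series in $u - u_0$,
$\widehat{v} - v(u_0)$ and $\hbar$.

By Lemma \ref{flat}, $N$ is a free $\C[[u - u_0, \hbar]]$-module with basis
$1_N$. Therefore $\widehat{v} \cdot 1_N = \theta \cdot 1_N$ for a series
$\theta = v(u) + \hbar \theta_1(u) + \ldots$. Set
$$
\psi = \exp\Big(\frac{2}{\hbar} \int_{u_0}^u \theta\, du\Big) =
e^{\Phi/\hbar} (\psi_0 + \hbar \psi_1 + \ldots).
$$
Since $\widehat{v} \psi = \theta \psi$, the assignment $1_N \mapsto \psi$ is
an isomorphism of $N$ with the module $\C[[u - u_0, \hbar]] \psi$ over the
Weyl algebra. In particular the peripheral ideal annihilates $\psi$.

It remains to find $\psi_0$. The component of $\X(M)$ through $\rho$ maps onto
a dense subset of a curve in $\X(\Sigma)$. Choose a regular function $P$ which
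vanishes to order one along this curve, and $p \in K(\Sigma)$ reducing to $P$.
Then $X_P$ is not identically zero on $\X(M)$ near $\rho$. As $\X(M)$ is
smooth at $\rho$, there is an invariant function $h$ on $R(F)$ with
$h(\rho) \neq 0$ and $hP = 0$ on the scheme $\X(M)$. This means that
$h \widetilde{P} = a_0 + b_0$ for some combinations $a$ and $b$ of lower and
upper slides. Hence \eqref{denom} holds for a function $Q$ which is regular
where $h \neq 0$.

The homomorphism $\Sk(F) \to \widehat{\A}/\hbar^2$ sends $h$ to a unit, so it
extends to symbols with powers of $h$ as denominators. The first two terms on
the right of \eqref{denom} map to zero in $N/\hbar^2 N$. Thus
$\widehat{p}\, \psi = (\hbar Q + O(\hbar^2)) \psi$. Comparing \eqref{expand}
with Lemma \ref{local} we get $\dv_{\psi_0^2 du} X_P = \dv_\tau X_P$, that is
$X_P(\psi_0^2/T) = 0$. Therefore $\psi_0^2/T$ is constant, and a constant
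multiple of $\psi$ has the required form. $\square$

\begin{corr}
\label{knots}
For the exterior of a hyperbolic knot in $S^3$, the conclusion of Theorem
\ref{wkb} holds at all but finitely many points of the geometric component of
the character variety.
\end{corr}
\textit{Proof.} This component is a curve on which the trace of $\mathfrak{m}$
is not constant. A lift of the hyperbolic holonomy is irreducible and has
$\dim H^1(M) = 1$, cf. \cite{Po}. Hence each assumption of the theorem holds on
a non-empty Zariski open subset of the curve. $\square$

\bigskip
\noindent
\textbf{Remark.} The peripheral ideal of a knot is non-zero by \cite{BD}.
Theorem \ref{wkb} concerns formal solutions of the recurrences which come from
this ideal. We make no claim about the recurrence of minimal order, or about
the analytic asymptotics of the colored Jones polynomials.

\begin{thebibliography}{DGLZ}

\bibitem[AMR]{AMR} J. E. Andersen, J. Mattes, N. Reshetikhin, The Poisson
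structure on the moduli space of flat connections and chord diagrams,
Topology 35 (1996).

\bibitem[BGP]{BGP} V. Baranovsky, V. Ginzburg, J. Pecharich, Deformation of
line bundles on coisotropic subvarieties, arXiv preprint (2009).

\bibitem[BD]{BD} G. Belletti, R. Detcherry, An effective proof of finiteness
for Kauffman bracket skein modules, arXiv preprint (2025).

\bibitem[BK]{BK} R. Bezrukavnikov, D. Kaledin, Fedosov quantization in
algebraic context, Mosc. Math. J. 4 (2004).

\bibitem[BFK]{BFK} D. Bullock, C. Frohman, J. Kania-Bartoszy\'nska,
Understanding the Kauffman bracket skein module, J. Knot Theory Ramifications
8 (1999).

\bibitem[CM]{CM} L. Charles, J. March\'e, Knot state asymptotics II: Witten
conjecture and irreducible representations, Publ. Math. IH\'ES 121 (2015);
arXiv:1107.1646.

\bibitem[DGLZ]{DGLZ} T. Dimofte, S. Gukov, J. Lenells, D. Zagier, Exact
results for perturbative Chern--Simons theory with complex gauge group,
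Commun. Number Theory Phys. 3 (2009).

\bibitem[Dr]{Dr} V. Drinfeld, Quasi-Hopf algebras, Leningrad Math. J. 1
(1990).

\bibitem[Du]{Du} J. Dubois, Non abelian Reidemeister torsion and volume form
on the $SU(2)$-representation space of knot groups, Ann. Inst. Fourier 55
(2005).

\bibitem[FR]{FR} V. Fock, A. Rosly, Poisson structure on moduli of flat
connections on Riemann surfaces and the $r$-matrix, Amer. Math. Soc. Transl.
Ser. 2, 191 (1999).

\bibitem[FG]{FG} C. Frohman, R. Gelca, Skein modules and the noncommutative
torus, Trans. Amer. Math. Soc. 352 (2000).

\bibitem[FGL]{FGL} C. Frohman, R. Gelca, W. Lofaro, The $A$-polynomial from
the noncommutative viewpoint, Trans. Amer. Math. Soc. 354 (2002).

\bibitem[Go]{Go} W. Goldman, Invariant functions on Lie groups and
Hamiltonian flows of surface group representations, Invent. Math. 85 (1986).

\bibitem[GM]{GM} S. Gukov, H. Murakami, $SL(2,\C)$ Chern--Simons theory and
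the asymptotic behavior of the colored Jones polynomial, Lett. Math. Phys. 86
(2008).

\bibitem[GS]{GS} S. Gukov, P. Su{\l}kowski, A-polynomial, B-model, and
quantization, arXiv:1108.0002.

\bibitem[GJS]{GJS} S. Gunningham, D. Jordan, P. Safronov, The finiteness
conjecture for skein modules, Invent. Math. 232 (2023).

\bibitem[Ma]{Ma} J. March\'e, The Kauffman skein module at first order,
arXiv:1510.09111.

\bibitem[Po]{Po} J. Porti, Torsion de Reidemeister pour les vari\'et\'es
hyperboliques, Mem. Amer. Math. Soc. 128 (1997).

\bibitem[Pr]{Pr} J. Przytycki, Fundamentals of Kauffman bracket skein modules,
Kobe J. Math. 16 (1999).

\bibitem[PS]{PS} J. Przytycki, A. Sikora, On skein algebras and
$Sl_2(\C)$-character varieties, Topology 39 (2000).

\bibitem[RT]{RT} N. Reshetikhin, V. Turaev, Ribbon graphs and their invariants
derived from quantum groups, Comm. Math. Phys. 127 (1990).

\bibitem[SP]{SP} Skein modules via perverse sheaves, arXiv:2612.40928.

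\end{thebibliography}

\end{document}
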